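\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}\def\E{\mathbf E}\def\R{\mathbf R}\def\N{\mathbf N}\def\Z{\mathbf Z}
\def\CA{\mathcal A}\def\CT{\mathcal T}\def\CS{\mathcal S}\def\CM{\mathcal M}
\def\CF{\mathcal F}\def\CR{\mathcal R}\def\CE{\mathcal E}
\def\ff{\mathfrak f}\def\oo{\mathfrak o}\def\mm{\mathsf m}\def\aa{\mathsf a}
\def\us{\underline s}\def\Var{\operatorname{Var}}

\begin{document}
\title{A Wong--Zakai theorem in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
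We study a semilinear heat equation on the two-dimensional torus with a rapidly oscillating random potential of scaling-critical amplitude. The potential has correlation length $\eps$, and its correlation time may be as large as $\eps^2$ divided by a power of $|\log\eps|$. For smooth, positive, periodic nonlinearities with Lipschitz constant below the Dunlap--Gu threshold, we construct a deterministic counterterm, depending only on the value of the solution, which makes the solution asymptotic to that of the It\^o equation. This yields a law of large numbers, a central limit theorem, and pointwise limits described by a forward-backward SDE. The counterterm is not given by an expansion. It comes from a renormalisation group argument with a diverging number of relevant directions, which rests on a monotonicity property of the decoupling flow.

\medskip\noindent\textbf{Keywords:} Wong--Zakai theorem, critical SPDE, homogenisation, renormalisation group.
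\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be a cylindrical Wiener process on $L^2(\R^2/\Z^2)$, and let $\varrho$ be a smooth radial probability density supported in the unit ball. For $\eps,\delta\in(0,1)$ set
\[
\beta=(\log\eps^{-2})^{-1/2},\qquad B^\eps=\sqrt{4\pi}\,\eps^{-2}\varrho(\cdot/\eps)*W,
\]
and let $\eta_\eps$ be the time derivative of the piecewise linear interpolation of $B^\eps$ with mesh $\delta\eps^2$. We wish to compare the solution of the random PDE
\begin{equation}\label{e:WZ}
\partial_tu_\eps=\tfrac12\Delta u_\eps+H(u_\eps)+\beta G(u_\eps)\eta_\eps
-\eps^{-2}\bigl(2\pi\beta^2\|\varrho\|_{L^2}^2\,GG'-R\bigr)(u_\eps)
\end{equation}
with that of the It\^o equation
\begin{equation}\label{e:Ito}
dv_\eps=\bigl(\tfrac12\Delta v_\eps+H(v_\eps)\bigr)dt+\beta G(v_\eps)\,dB^\eps,
\end{equation}
both started from a fixed $u_0\in\mathcal C^{1/2}$. The term containing $GG'$ is the It\^o--Stratonovich correction. The function $R\colon\R\to\R$ is a further counterterm, which is at our disposal.

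For fixed $\eps$ and $\delta\to0$ this is the problem of Wong and Zakai \cite{WZ}, and one takes $R=0$. Two joint limits were treated by Hairer and Pardoux using regularity structures \cite{Hai}. In \cite{HP15} they proved a Wong--Zakai theorem in dimension one; see \cite{CS} for non-Gaussian noise. In \cite{HP21} they proved a law of large numbers and a central limit theorem in dimensions $d\le3$ for potentials of amplitude $\eps^{-1}$. Both problems are subcritical, so only finitely many corrections occur. The potential in \eqref{e:WZ} has amplitude $\eps^{-2}$ up to logarithms. This is critical, and divergences occur at every order of perturbation theory.

Earlier results at this amplitude use either linearity or whiteness in time. For linear $G$ see \cite{CSZ}, and, for potentials correlated in time, \cite{Kot} in dimension two and \cite{GRZ} in higher dimensions. For nonlinear $G$ and $H=0$, Dunlap and Gu \cite{DG} identified the pointwise limit of \eqref{e:Ito} on the plane when $\|G'\|_\infty<1$. Their result was extended in \cite{DGr1}, and Gaussian fluctuations were obtained in \cite{Tao,DGr2}. The works \cite{DGr1,DGr2} also cover fields which solve the mild form of \eqref{e:Ito} up to a small error. For \eqref{e:WZ}, showing that this error is small is the whole difficulty. Other critical equations, which are linear or polynomial in the solution, have recently been renormalised in \cite{GR,DS,Fer}.

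\begin{assumption}\label{ass}
The function $G$ is smooth, positive and periodic, and $\|G'\|_\infty<1$. The function $H$ is smooth and bounded, with bounded derivatives.
\end{assumption}

\begin{theorem}\label{theo:main}
For every $n\ge2$ there is an $n'$ such that the following holds under Assumption~\ref{ass}. For $\eps$ small enough and $\eps^n\le\delta\le\beta^{n'}$, there is a smooth periodic function $R=R_{\eps,\delta}$, independent of $H$ and $u_0$, such that $\|R\|_{\mathcal C^1}\le\beta^n$ and
\[
\sup_{t\le1}\sup_x\|u_\eps(t,x)-v_\eps(t,x)\|_{L^2(\Omega)}\le\beta^n.
\]
\end{theorem}

The proof is completed in Section~\ref{sec:fix}. To describe the limit, let $J$ solve the decoupling equation of \cite{DG},
\begin{equation}\label{e:J}
\partial_qJ=\tfrac12JJ'',\qquad J(0,m)=G^2(m),
\end{equation}
where primes denote derivatives in $m$. By the maximum principle $J$ stays between $\min G^2$ and $\max G^2$, so it is global and smooth. Given a function $g$, let $\bar g$ solve $\partial_q\bar g=\frac12J\bar g''$ with $\bar g(0,\cdot)=g$. Set $H_{\rm eff}=\bar H(1,\cdot)$, and let $\bar u$ solve
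\[
\partial_t\bar u=\tfrac12\Delta\bar u+H_{\rm eff}(\bar u),\qquad\bar u(0)=u_0 .
\]

\begin{theorem}\label{theo:CLT}
In the setting of Theorem~\ref{theo:main}, the following hold as $\eps\to0$.
\begin{enumerate}
\item For $t\in(0,1]$, $u_\eps(t,x)$ converges in law to $\Xi_1$, where $\Xi_0=\bar u(t,x)$, $d\Xi_q=\sqrt{J(1-q,\Xi_q)}\,db_q$, and $b$ is a Brownian motion.
\item The field $\beta^{-1}(u_\eps-\bar u)$, tested at finitely many times against smooth functions, converges in law to the solution of
\[
d\,\mathcal U=\bigl(\tfrac12\Delta\mathcal U+H_{\rm eff}'(\bar u)\,\mathcal U\bigr)dt+\sqrt{4\pi J(1,\bar u)}\,dW,\qquad\mathcal U(0)=0 .
\]
\end{enumerate}
\end{theorem}

This is the counterpart of the two theorems of \cite{HP21} at the critical amplitude. We deduce it from Theorem~\ref{theo:main} in Section~\ref{sec:Ito}.

\begin{remark}
The power $\eps^2$ in the mesh cannot be lowered. Take mesh $a=\eps^{2\gamma}$ with $0<\gamma<1$, and $H=0$. With $P$ the heat semigroup and $\bar P=a^{-1}\int_0^aP_r\,dr$, the variable $Z=\beta\int_0^a(P_{a-s}-\bar P)\,dB^\eps_s(0)$ has bounded variance and is independent of $\eta_\eps$. It\^o's isometry gives $\E[v_\eps(a,0)Z]\ge(1-\gamma)\min G-O(\beta^2)$. Hence no function of $\eta_\eps$ approximates $v_\eps$.
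\end{remark}

\begin{remark}
We do not reach $\delta=1$, because the proof loses fixed powers of $|\log\eps|$ and uses $\delta$ to absorb them. We also use that the noise is Gaussian and that $G$ is positive and periodic. Every smooth positive function on a compact interval with $|G'|<1$ is the restriction of such a $G$.
\end{remark}

We now explain informally where $R$ comes from. If $R=0$, one time step started from a constant produces a drift with leading term proportional to $\delta\beta^2\eps^{-2}GG'$. It diverges once the mesh is much larger than $\eps^4$. When $\delta$ is a power of $\beta$, so do all further terms of the expansion in $\delta$ and $\beta$. We would need to sum this expansion with precision $\eps^2=e^{-1/\beta^2}$.

We follow the drift through the scales instead. At time scale $t\eps^2$, a drift $g(u)$ acts like $\bar g(q,u)$ with $q=\beta^2\log t$, and it acts for a time $t$. The $k$th eigenvalue of $-J\partial_m^2$ is close to $k^2\gamma(q)$, where $\gamma=(2\pi/\int J^{-1/2}dm)^2$. The strength of the $k$th mode therefore grows at rate $1-\frac12\beta^2k^2\gamma(q)$ in $\log t$, as for the vertex operators of the sine-Gordon model. About $1/\beta$ modes are relevant, and this set changes with the scale. A mode which first decays and then grows could only be controlled by an exponentially large counterterm. This never happens, because
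\begin{equation}\label{e:length}
\frac d{dq}\int J^{-1/2}\,dm=-\frac14\int J^{-1/2}J''\,dm=-\frac18\int J^{-3/2}(J')^2\,dm\le0,
\end{equation}
with integrals over one period. Modes only pass from relevant to irrelevant, and we choose $R$ so that each of them vanishes at the scale where it does so. The sign in \eqref{e:length} plays the part of the Nirenberg--Treves solvability condition \cite{NT}.

The iteration over scales is in the spirit of \cite{Kup}. Marginal terms are written as coboundaries, as in Varadhan's non-gradient method \cite{Var}. Irrelevant terms are controlled by a version of the asymptotic strong Feller property of Hairer and Mattingly \cite{HM}.

Section~\ref{sec:set} fixes notation and Section~\ref{sec:Ito} treats the It\^o equation. Section~\ref{sec:stab} shows that a drift which is a sum of small coboundaries has no effect. Section~\ref{sec:RG} performs one step of the renormalisation group, and Section~\ref{sec:fix} constructs $R$. The appendix contains the estimates for a single time step.

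\section{Setting and notation}\label{sec:set}

After rescaling $u$, we may assume that $G$ has period $1$.

\subsection{Microscopic variables}

Set $T=\eps^{-2}=e^{1/\beta^2}$ and rescale diffusively, so that the time horizon is $T$ and the mesh is $\delta$. A \emph{field} is a continuous function on $\R^2$ with period $\sqrt T$ in each variable. The process $B=\sqrt{4\pi}\varrho*W$ has spatial covariance $\kappa$, the periodisation of $4\pi\varrho*\varrho$. We write $\us$ for the last time in the grid $\delta\N$ not exceeding $s$, and $\eta_s=(B_{\us+\delta}-B_{\us})/\delta$. The equations become
\begin{align}
\partial_tu&=\tfrac12\Delta u+\beta G(u)\eta-\tfrac12\beta^2\kappa(0)GG'(u)+R(u)+\ff,\label{e:u}\\
dv&=(\tfrac12\Delta v+\ff)\,dt+\beta G(v)\,dB.\label{e:v}
\end{align}
Here $\ff$ is a bounded \emph{forcing}, for example $H(u)/T$. In \eqref{e:u}, $\ff_s$ is $\CF_{\us+\delta}$-measurable, and in \eqref{e:v} it is adapted. Unless we say otherwise $\ff=0$, and $u^\phi,v^\phi$ denote the solutions started from $\phi$. We always have $\|R\|_{\mathcal C^1}\le1$.

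Let $P_r$ denote both $e^{r\Delta/2}$ and its kernel on $\R^2$. Set
\[
Q_r=P_r\cdot(\kappa*P_r),\qquad\mm(r)=\int Q_r,\qquad q(t)=\beta^2\int_0^t\mm(r)\,dr .
\]
Then $\mm$ is decreasing, while $r\mm(r)=\frac1{4\pi}\int\kappa(y)e^{-|y|^2/4r}dy$ is increasing. For $r\le CT$ we have $\mm(r)\asymp1/(1+r)$, $Q_r\le C\mm(r)P_r$ and $q(r)=\beta^2(\log(1+r)+O(1))$. Since $4\pi rP_r^2=P_{r/2}$, for $1\le r\le\beta T$ we have
\begin{equation}\label{e:Q}
|r\mm(r)-1|\le C(r^{-1/2}+\beta^2),\qquad|Q_r/\mm(r)-P_{r/2}|\le C(r^{-1/2}+\beta^2)P_{2r}.
\end{equation}
For $1\le\tau\le T$ we use the weight $\omega_\tau(x)=(2\pi\tau)^{-1}e^{-|x|/\sqrt\tau}$, and set
\[
d_\tau(\phi,\psi)^2=\int\omega_\tau|\phi-\psi|^2,\qquad\|z\|_\tau^2=\E\int\omega_\tau z^2 .
\]
It\^o's isometry gives $\E|\int_0^tP_{t-s}(z_sdB_s)|^2\le\int_0^tQ_{t-s}*\E z_s^2\,ds$. Hence, for $t\le\tau$,
\begin{equation}\label{e:iso}
\Bigl\|\beta\int_0^tP_{t-s}(z_s\,dB_s)\Bigr\|_\tau^2\le\beta^2\int_0^t\mm_\tau(t-s)\|z_s\|_\tau^2\,ds,
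\qquad\beta^2\int_0^\tau\mm_\tau\le1+C\beta^2,
\end{equation}
where $\mm_\tau(r)=\mm(r)(1+C\sqrt{r/\tau})$. The same holds with $t-\us$ in place of $t-s$, and for the norm $\sup_x\|z(x)\|_{L^2}$. The condition $\|G'\|_\infty<1$ is only used together with \eqref{e:iso}.

\subsection{Scales and observables}

Constants $C$ do not depend on $\eps$, $\delta$, $R$ or the scale under consideration. An \emph{exponent} written as $O(1)$ is a numerical constant, independent in particular of $n$ and of the integer $M$ below. Set
\[
\ell=\lceil\log(1/\beta)\rceil,\qquad L=\lceil e^{\sqrt\ell}\rceil,
\]
so that $\ell^C\ll L$ and $L^C\ll\beta^{-1}$ for every $C$. We fix a large numerical integer $A$ in Section~\ref{sec:step}, and then a much larger one, $M$. We set
\[
\varsigma=\beta^{n+3M},\qquad\mu=\beta^{n+5M},\qquad n'=8(n+5M),
\]
so that $T^{-n}\le\delta\le\mu^8$. The scales are $t_0=1$, a multiple $t_1\in[\beta^{-1/10},2\beta^{-1/10}]$ of $8L^A\delta$, and $t_{j+1}=L^2t_j$ for $j\ge1$. The last \emph{level} $\bar\jmath\le\beta^{-2}$ is the first $j$ with $t_j\ge\beta^2T$.

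For real $j\in[0,\bar\jmath+1]$, the set of good fields is
\[
\CA_j=\{\phi:|\phi|_*\le\Lambda(\beta^{-4}-j\beta^{-1})\},\qquad
|\phi|_*=\|\phi\|_\infty+\sup_{x,y}\frac{|\phi(x)-\phi(y)|}{(|x-y|+\sqrt\delta)^{1/2}},
\]
where $\Lambda=\beta^{-O(1)}$ is fixed in Proposition~\ref{prop:stab}. These sets are convex and are preserved by translations and by $P_r$.

An \emph{observable} is a function $F$ of a field. We also regard $F(\phi)$ as the field $x\mapsto F(\phi(x+\cdot))$, which defines the observable $P_aF$. We set $\CT_aF(\phi)=\E F(u^\phi_a)$ for grid times $a$, and $\CS_aF(\phi)=\E F(v^\phi_a)$. Both operators commute with $P$. We call $F$ \emph{symmetric} if it is invariant under $\phi\mapsto\phi+1$ and under the symmetries of the square. With $\nu_j=\exp(j\beta^{-3}-\beta^{-6})$, let $|F|_j$ be the least constant such that
\[
|F(\phi)|\le|F|_j,\qquad|F(\phi)-F(\psi)|\le|F|_j\bigl(d_{t_j}(\phi,\psi)+\nu_j\bigr),\qquad\phi,\psi\in\CA_j .
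\]

At level $j$, a quantity is \emph{negligible} if it is at most $T^C\nu_j$. It is then much smaller than $\nu_{j+1}/T$. An event is \emph{rare} if its probability is at most $e^{-\beta^{-7}}$. Our rare events are unions of at most $T^{C(j+1)}\le e^{C\beta^{-4}}$ events of probability at most $e^{-\beta^{-8}}$. Every observable that we estimate is built in at most $\bar\jmath$ rounds from observables of quadratic growth, and each round costs a factor $T^C$. Such observables obey
\begin{equation}\label{e:temp}
|F(\phi)|\le e^{\beta^{-5}}(1+\|\phi\|_\infty)^2
\end{equation}
for all fields. We assume \eqref{e:temp} throughout. Rare events then contribute negligibly to all expectations, and we discard them without comment.

\subsection{One time step}

Write $S\phi=u^\phi_\delta$, and define the drift and the martingale error of one step by
\[
N(\phi)=\delta^{-1}(\E S\phi-P_\delta\phi),\qquad\CM(\phi)=S\phi-\E S\phi-\beta P_\delta(G(\phi)B_\delta).
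\]
The variable $\Upsilon=1+\delta^{-1/2}\|B_\delta\|_{\mathcal C^1}$ has mean at most $C/\beta$ and Gaussian tails. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:one}
For $\phi,\psi\in\CA_0$ we have, pointwise in space,
\begin{align}
|N(\phi)-R(\phi)|+\delta^{-1/2}\|\CM(\phi)\|_{L^2}&\le\beta^{-O(1)}\delta^{1/4},\label{e:N}\\
|N(\phi)-N(\psi)|+\delta^{-1/2}\|\CM(\phi)-\CM(\psi)\|_{L^2}&\le\beta^{-O(1)}(\delta^{1/4}+\|R\|_{\mathcal C^1})\bigl(P_\delta|\phi-\psi|^2\bigr)^{1/2}.\label{e:NLip}
\end{align}
For every field, $|S\phi-P_\delta\phi|\le C\sqrt\delta\,\Upsilon$. A forcing changes $S\phi$ by $\int_0^\delta P_{\delta-s}\ff_s\,ds$, up to an error at most $C\delta^{3/2}\Upsilon e^{C\sqrt\delta\Upsilon}\|\ff\|_\infty$. If two realisations of $W$ with $\Upsilon\le\beta^{-5}$ agree within distance $\rho$ of $x$, then the corresponding values of $S\phi(x)$, and those of $\CM(\phi)(x)$, differ by at most $Ce^{-\rho}$.
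\end{lemma}

We set $F_0=P_{a_0}N$ with $a_0=(\beta^7/\Lambda)^4$. The lemma gives
\begin{equation}\label{e:F0}
\begin{aligned}
|F_0|_0&\le\beta^{-O(1)}(\delta^{1/4}+\|R\|_{\mathcal C^1}),\\
|F_0(\phi)-R(\phi(0))|&\le C\beta^3\|R'\|_\infty+\beta^{-O(1)}\delta^{1/4}\qquad(\phi\in\CA_0).
\end{aligned}
\end{equation}

\section{Limit theorems for the It\^o equation}\label{sec:Ito}

We need the one-point limit of \cite{DG} with a weak error of nearly $\beta^2$, so we give a proof. Let $\zeta_t=v^\phi_t-P_t\phi$. Since $G$ is bounded, $\zeta$ has sub-Gaussian values and increments. For $t,r\le CT$ and $|x-y|\le2$ this gives
\begin{equation}\label{e:zeta}
\|P_r\zeta_t(x)\|_{L^p}^2\le C_p\beta^2\log\Bigl(1+\frac t{1+r}\Bigr),\quad
\|\zeta_t(x)-\zeta_t(y)\|_{L^2}\le C\beta,\quad\E\|\zeta_t\|_\infty^2\le C\beta^{-2}.
\end{equation}
The fundamental solution of the linearised equation, from time $s$ to time $t$, is nonnegative and has conditional mean $P_{t-s}$ given $\CF_s$. By the Clark--Ocone formula, whenever $|\psi|\le P_r$,
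\begin{equation}\label{e:var}
\Var\int\psi\,g(v^\phi_t)\le C\|g'\|_\infty^2\,\beta^2\int_0^t\mm(r+s)\,ds\le C\|g'\|_\infty^2\,\beta^2\log(1+t/r).
\end{equation}
For fixed $r_0$ and $r=r_0-s$, the process $X_s=P_rv_s(0)$ is a martingale. We have $d\langle X\rangle_s=\beta^2\mm(r)\Sigma_s\,ds$, where $\Sigma$ is bounded and
\begin{equation}\label{e:Sigma}
\mm(r)\Sigma_s=\int Q_r\,G^2(v_s)-\frac12\iint P_r(y)P_r(y')\kappa(y-y')\bigl(G(v_s(y))-G(v_s(y'))\bigr)^2dy\,dy'.
\end{equation}

\begin{lemma}\label{lem:weak}
Let $b\ge1$ and $g\in\mathcal C_b^\infty$. For $\|\phi\|_\infty\le\beta^{-b}$ and $t\le T$,
\[
|\E g(v^\phi_t(0))-\bar g(q(t),P_t\phi(0))|\le C\beta^2\ell .
\]
\end{lemma}

\begin{proof}
Let $e(t)$ be the supremum, over all fields, of the left side for $g=G^2$ divided by $1+\beta^b\|\phi\|_\infty$. Fields with $\|\phi\|_\infty>\beta^{-b-2}$ contribute at most $C\beta^2$, so we assume the opposite inequality. With $r_0=t$, It\^o's formula expresses the error for a general $g$ as
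\[
\frac{\beta^2}2\int_0^t\E\bigl[\bar g''(q(r),X_s)\bigl(\Sigma_s-J(q(r),X_s)\bigr)\bigr]\mm(r)\,dr .
\]
Set $r_+=\beta^{-2b-8}r$. The ranges $r\le1$ and $r_+\ge t/2$ contribute $O(\beta^2\ell)$. In the remaining range $|\nabla P_s\phi|\le C\beta^2$. By \eqref{e:zeta} we may then drop the double integral in \eqref{e:Sigma}, changing $\Sigma_s$ by $O(\beta^2)$ in $L^1$.

Condition on $\CF_{s-r_+}$, and put $\chi=v_{s-r_+}$ and $m=P_{r+r_+}\chi(0)$. By \eqref{e:zeta} and \eqref{e:var}, both factors in the expectation have conditional variance $O(\beta^2\ell)$, which bounds their covariance. The conditional mean of $J(q(r),X_s)$ is $J(q(r),m)+O(\beta^2\ell)$. That of $\Sigma_s$ is
\[
\mm(r)^{-1}\int Q_r\,J(q(r_+),P_{r_+}\chi)+O\bigl(e(r_+)(1+\beta^b\|\chi\|_\infty)\bigr),
\]
and the first term here equals $J(q(r),m)+O(\beta^2\ell+\beta^{b+4}\|\chi\|_\infty)$. Altogether the error is at most
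\[
C(1+\beta^b\|\phi\|_\infty)\Bigl(\beta^2\ell+\beta^2\int_1^te(r)\frac{dr}r\Bigr).
\]
Taking $g=G^2$, Gronwall's lemma gives $e\le C\beta^2\ell$. The general case follows.
\end{proof}

Conditioning on $\CF_{s-a}$ and using \eqref{e:var}, we deduce that for $|\psi|\le P_r$ and $a\le s$,
\begin{equation}\label{e:repl}
\Bigl\|\int\psi\,\bigl(g(v_s)-\bar g(q(a),P_av_{s-a})\bigr)\Bigr\|_{L^2}\le C\beta^2\ell+C\beta\sqrt{a/r}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:CLT}]
By Theorem~\ref{theo:main} it is enough to consider $v=v_\eps$. In this proof we use macroscopic variables. Let $a=\beta^4$, and set $\tilde v_t=P_av_{t-a}$ for $t\ge a$ and $\tilde v_t=P_tu_0$ for $t<a$. By \eqref{e:iso}, removing $H$ for a time $a$ changes $v$ by $O(a)$ in $L^2$. So Lemma~\ref{lem:weak} and \eqref{e:repl} remain valid on such intervals, and $q(aT)=1+O(\beta^2\ell)$. The mild form of the equation becomes
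\[
\tilde v_t=P_tu_0+\int_0^tP_{t-s}H_{\rm eff}(\tilde v_s)\,ds+O_{L^2}(\beta\sqrt\ell).
\]
Hence $\|\tilde v_t(x)-\bar u(t,x)\|_{L^2}\le C\beta\sqrt\ell$. Lemma~\ref{lem:weak} now gives $\E g(v_t(x))\to\bar g(1,\bar u(t,x))=\E g(\Xi_1)$.

For the second claim, let $\varphi$ solve $-\partial_s\varphi=\frac12\Delta\varphi+H_{\rm eff}'(\bar u)\varphi$ with a smooth terminal value at time $t$. Then
\[
\langle v_t-\bar u_t,\varphi_t\rangle=\int_0^t\bigl\langle H(v)-H_{\rm eff}(\bar u)-H_{\rm eff}'(\bar u)(v-\bar u),\varphi\bigr\rangle\,ds+\beta\int_0^t\langle\varphi\,G(v),dB^\eps\rangle .
\]
In the first integral, \eqref{e:repl} and \eqref{e:zeta} let us replace $H(v)$ by $H_{\rm eff}(\tilde v)$ and $v$ by $\tilde v$. Taylor's formula then shows that this integral is $O(\beta^2\ell)$ in $L^1$. Expanding as in \eqref{e:Sigma} and using \eqref{e:repl}, the bracket of $\int\langle\varphi G(v),dB^\eps\rangle$ converges in probability to $4\pi\int\langle\varphi^2,J(1,\bar u)\rangle ds$. The martingale central limit theorem, applied to linear combinations of such $\varphi$, concludes the proof.
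\end{proof}

\section{Coboundaries do not affect the dynamics}\label{sec:stab}

A \emph{coboundary of level $i$} is a finite sum of observables $(\CT_a-1)V$ and $(P_a-1)V$, with grid times $a\le t_i$. Its \emph{cost} is the sum of the corresponding $|V|_i$. The induction over scales propagates the following hypothesis.

\medskip\noindent
$(\mathrm H_j)$ \emph{We have $\|R\|_{\mathcal C^1}\le\varsigma$. There are observables $F_1,\dots,F_j$ such that $|F_i|_i\le\varsigma/t_i$ for $0\le i\le j$, and $F_{i-1}-F_i$ is a coboundary of level $i$ and cost at most $\varsigma/t_i$ for $1\le i\le j$.}
\medskip

For a solution of \eqref{e:u} and a grid time $t$, define the remainder $\CR_t(u)$ by
\begin{equation}\label{e:mild}
u_t=P_tu_0+\int_0^tP_{t-s}\ff_s\,ds+\beta\int_0^tP_{t-\us}\bigl(G(u_{\us})\,dB_s\bigr)+\CR_t(u).
\end{equation}

\begin{proposition}\label{prop:stab}
Assume $(\mathrm H_j)$. Let $4t_j\le\tau\le\beta^{-2}t_j\wedge T$ and $\phi,\psi\in\CA_{j+1/2}$. Let $u'$ solve \eqref{e:u} from $\psi$ with a forcing $|\ff|\le\aa/\tau$, where $\aa\le C$ is deterministic. The following hold at grid times $t\le\tau$.
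\begin{enumerate}
\item[(i)] Outside a rare event, $|u'_t-P_t\psi|_*\le\Lambda$ for all $t$.
\item[(ii)] $\|\CR_t(u')(x)\|_{L^2}\le\beta^{-O(1)}\varsigma$.
\item[(iii)] Let $z=u'-u^\phi$ and $y_t=P_t(\psi-\phi)+\int_0^tP_{t-s}\ff_s\,ds$. Up to negligible errors,
\[
\|z_t\|_\tau\le C(d_\tau(\phi,\psi)+\aa),\qquad
\|z_{\underline\tau}\|_\tau\le C\sup_{t\ge\tau/2}\|y_t\|_\tau+\beta\ell\,(d_\tau(\phi,\psi)+\aa).
\]
\end{enumerate}
For \eqref{e:v}, statements (i) and (iii) hold for all fields and all $1\le\tau\le T$, with no hypothesis.
\end{proposition}

\begin{proof}
We use induction on $j$. Set $I_t(F)=\delta\sum_{s<t}P_{t-s-\delta}F(u'_s)$, with the sum over grid times. By Lemma~\ref{lem:one},
\[
\CR_t(u')=I_t(N)+\sum_{s<t}P_{t-s-\delta}\CM_s(u'_s)+O(\beta^{-O(1)}\sqrt\delta\,\aa)
\]
outside a rare event. Here $\CM_s$ is $\CM$ for the noise on $[s,s+\delta]$. We stop all sums at the first time at which the bound in (i) fails, so that they only involve $u'_s\in\CA_{j+1/4}$. Let $V$ be an observable occurring in the coboundary of level $i\le j$, with time $a$. We truncate it at $\pm|V|_i$, which has a negligible effect. The proposition at level $i-1$, with $\tau=t_i$, applies to all data in $\CA_j$.

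\smallskip\noindent\textbf{Step 1: locality.}
Let $\chi\in\CA_{j+1/4}$ and $\rho=\beta^{-8}\sqrt{t_i}$. Resample $W$ during one time step, outside the ball of radius $\rho$ around a point $x$. At the end of that step, by Lemma~\ref{lem:one} and (i) at level $i-1$, the two solutions from $\chi$ are negligibly close for $d_{t_i}$ centred at $x$. By (iii) at level $i-1$, the variable $V(u^\chi_a)(x)$ changes negligibly in $L^2$. There are at most $T^C$ steps. The Efron--Stein inequality therefore shows that this variable is negligibly close in $L^2$ to a function of the noise in the ball. The same is true of $S\chi(x)$ and $\CM(\chi)(x)$, with $\rho=\beta^{-8}$.

Let $\xi$ be a centred random field with this property. The local approximations at points more than $2\rho$ apart on the torus are independent. Hence, up to the square of a negligible quantity,
\begin{equation}\label{e:dec}
\E|P_r\xi|^2\le C(1\wedge\rho^2/r)\,P_r\E\xi^2 .
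\end{equation}
We will also use that $a\sum_{0\le la\le T}(1\wedge\rho^2/(la))\le C\rho^2\beta^{-2}$.

\smallskip\noindent\textbf{Step 2: decomposition of the drift.}
Call a sum $\delta\sum_{s<t}\Gamma_{t,s}*F(u'_s)$ \emph{direct}, and call $\delta\sum_s\int|\Gamma_{t,s}(x)|e^{|x|/\sqrt\tau}dx$ its mass. The weighted integral of $|P_{r+a}-P_r|$ is at most $C(1\wedge a/r)$. So $I_t((P_a-1)V)$ is direct in $V$, with mass at most $Ct_i\beta^{-2}$. Likewise $I_t(N-F_0)$ is direct in $N$ with mass at most $C\beta^{-2}$, and $I_t(F_j)$ is direct with mass at most $Ct_j\beta^{-2}$.

It remains to consider $I_t((\CT_a-1)V)$. The times $s\ge t-a$ give a direct term of mass at most $Ca$, and by induction $\CT_aV$ obeys the same bounds as $V$ on $\CA_{j+1/4}$, up to a constant. For $s<t-a$, let $\tilde u$ be the unforced solution started from $u'_s$ at time $s$. Then
\begin{equation}\label{e:split}
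(\CT_a-1)V(u'_s)=\bigl[V(u'_{s+a})-V(u'_s)\bigr]+\bigl[V(\tilde u_{s+a})-V(u'_{s+a})\bigr]+\bigl[\CT_aV(u'_s)-V(\tilde u_{s+a})\bigr].
\end{equation}
After a shift of the summation index, the first bracket gives a direct term of mass at most $Ct_i\beta^{-2}$. By (iii) at level $i-1$, the second has conditional $L^2$ norm at most $C\varsigma\aa/\tau$, up to a negligible error. For the last two brackets we write $\delta\sum_s$ as the average, over residue classes modulo $a$, of the sums $a\sum_s$ within a class. Within a class, the third bracket is a sequence of martingale differences to which \eqref{e:dec} applies conditionally.

\smallskip\noindent\textbf{Step 3: proof of (i) and (ii).}
The direct terms add up to at most $\beta^{-O(1)}\varsigma$. In each residue class, the last two brackets give increments bounded by $2t_i|V|_i$. For the second bracket, the conditional means of their absolute values sum to at most $Ct_i|V|_i$. For the third, the conditional variances sum to at most $\beta^{-O(1)}(t_i|V|_i)^2$.

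We use Freedman's inequality \cite{Fre}: a martingale with increments at most $c$ and predictable variation at most $\sigma^2$ exceeds $\lambda$ with probability at most $\exp(-\lambda^2/(2\sigma^2+2c\lambda))$. It gives $|I_t(N)(x)|\le\beta^{-O(1)}\varsigma$ outside a rare event. This holds simultaneously on a net of mesh $T^{-C}$. It then holds for all $x$, because $I_t(N)$ is $T$-Lipschitz apart from its last summand. Separating the last unit of time, we obtain $|I_t(N)|_*\le1$.

The rest of $u'_t-P_t\psi$ consists of the forcing terms, whose norm $|\cdot|_*$ is bounded, and of $\sum_sP_{t-s-\delta}\xi_s$. Here $\xi_s$ is the centred increment $S\chi-\E S\chi$ at $\chi=u'_s$. Outside a rare event $|\xi_s|\le C\sqrt\delta\beta^{-5}$, and this sum is $T^C$-Lipschitz. By \eqref{e:dec} and Freedman's inequality its values are at most $\beta^{-O(1)}$. Since $\|P_r(x-\cdot)-P_r(x'-\cdot)\|_{L^1}\le C(1\wedge|x-x'|/\sqrt r)$, its spatial increments are at most $\beta^{-O(1)}(|x-x'|+\sqrt\delta)$. These exponents do not depend on $\Lambda$. We can therefore fix $\Lambda$ so that stopping is rare, which is (i). The terms $\CM_s$ are bounded by \eqref{e:N} and \eqref{e:dec}, and (ii) follows.

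\smallskip\noindent\textbf{Step 4: proof of (iii).}
Subtract the decompositions for $u'$ and $u^\phi$. As $\omega_\tau*\omega_{t_i}\le4\omega_\tau$, we have $\|V(u'_s)-V(u^\phi_s)\|_\tau\le C|V|_i\|z_s\|_\tau$ up to a negligible error. This bounds the direct terms. It also bounds the martingale terms, by \eqref{e:dec} applied to the differences. For $N$ and $\CM$ we use \eqref{e:NLip}. With $\bar z=\sup_t\|z_t\|_\tau$, we get, up to a negligible error,
\[
\|\CR_t(u')-\CR_t(u^\phi)\|_\tau\le\beta^{-O(1)}\varsigma(\bar z+\aa)\le\beta(\bar z+\aa).
\]
By \eqref{e:iso}, the difference of the stochastic integrals in \eqref{e:mild} is at most $\vartheta\bar z$ for a fixed $\vartheta<1$. This gives the first bound.

For the second, divide $[\tau/2,\tau]$ into $C\ell$ equal intervals. Let $\bar z_l$ be the supremum of $\|z_t\|_\tau$ from the start of the $l$th interval onwards. Splitting the integral in \eqref{e:iso} at that point gives
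\[
\bar z_{l+1}\le\sup_{t\ge\tau/2}\|y_t\|_\tau+\vartheta\bar z_l+C\beta\sqrt{\log\ell}\,(\bar z+\aa),
\]
and we iterate. For \eqref{e:v} there is no remainder, and (i) follows from the sub-Gaussian bounds on the stochastic convolution.
\end{proof}

\begin{corollary}\label{cor:close}
Under the same assumptions, $\|u^\phi_t(x)-v^\phi_t(x)\|_{L^2}\le\beta^{n+2M}$ for all $t\le\tau$. The same holds when the two equations carry the forcings $H(u)/T$ and $H(v)/T$.
\end{corollary}

\begin{proof}
Within one time step both solutions move by at most $\beta^{-O(1)}\delta^{1/4}$ in $L^2$. Hence $v$ satisfies \eqref{e:mild} with a remainder of that size. Subtract the two equations, and use (ii), \eqref{e:iso} and Gronwall's lemma.
\end{proof}

If $G$ is constant, then $R=0$ gives $N=0$, and the corollary proves Theorem~\ref{theo:main}. From now on $G$ is not constant.

\section{One step of the renormalisation group}\label{sec:RG}

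In this section we fix $1\le j<\bar\jmath$, assume $(\mathrm H_j)$, and write $t=t_j$ and $t'=t_{j+1}$. Note that $d_\tau\le Ld_{t'}$ for $\tau\in[t,t']$. We measure the oscillation of a field at scale $\tau$, in units of $\beta$, by the seminorm
\[
\oo_\tau(\phi)^2=\frac1{\beta^2\tau}\int_0^\tau d_\tau\bigl(P_s\phi,P_\tau\phi(0)\bigr)^2ds .
\]
The norm for the irrelevant part of the drift is
\[
\|K\|_j=\sup_{\CA_j}\frac{|K|}{w_j}+\beta^M|K|_j,\qquad w_j=(1+\oo_{t_j})^3 .
\]
Given $\phi$, we abbreviate $\oo=\oo_{t'}(\phi)$ and $m=P_{t'}\phi(0)$. Write $P_r\phi-m$ as the average of $P_{r-s}(P_s\phi-m)$ over $s\le t'/4$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{e:der}
|\nabla^l(P_r\phi-m)(y)|\le C_l\,\beta\oo\,t'^{-l/2}e^{|y|/\sqrt{t'}},\qquad r\in[t'/2,2t'].
\end{equation}
In particular $\oo_t(P_{t'-t}\phi)\le C\oo/L$. Together with \eqref{e:zeta}, this yields
\begin{equation}\label{e:weight}
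\|w_j(v^\phi_{t'-t})\|_{L^2}\le\ell^C(1+\oo/L)^3 .
\end{equation}

\subsection{Smoothing}

Write $u^{\psi,h}$ for the solution driven by $W+\int_0^\cdot h_s\,ds$, and set $\CE(h)=\exp(\int h\,dW-\frac12\|h\|_{L^2}^2)$. The next two lemmas hold for both $u$ and $v$.

\begin{lemma}\label{lem:control}
Let $\tau\in[4t,t']$ be a multiple of $8\delta$, and let $\phi,\psi\in\CA_{j+1/2}$. Consider functions $f$ on the torus supported in the ball of radius $\ell^2\sqrt\tau$. There is a linear map $f\mapsto h$, independent of $\phi$, such that $\|h\|_{L^2}\le C\ell^2\|f\|_\infty/\beta$ and, for $\|f\|_\infty\le\beta$,
\[
\|u^{\psi,h}_\tau-u^\phi_\tau\|_\tau\le Cd_\tau\bigl(f,P_{\tau/8}(\phi-\psi)\bigr)+C\beta^{1/20}\bigl(d_\tau(\phi,\psi)+\|f\|_\infty\bigr)
\]
up to a negligible error.
\end{lemma}

\begin{proof}
Let $g_s=\E G(v^\psi_s)\ge\min G$, and set
\[
h_s=\frac8{\sqrt{4\pi}\,\beta\tau}\,\frac{P_{\us-\tau/8}f}{\varrho*g_{\us}}\,\mathbf 1_{[\tau/8,\tau/4)}(s).
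\]
The shift acts as the forcing $\ff=\sqrt{4\pi}\beta G(u^{\psi,h})\,\varrho*h$, for which $\aa\le C\|f\|_\infty$.

Consider $\int P_{r-s}\ff_s\,ds$ for $r\in[\tau/2,\tau]$. Replace $G(u^{\psi,h}_s)$ successively by $G(u^{\psi}_{\us})$, by $G(v^\psi_{\us})$ and by $g_{\us}$. By Proposition~\ref{prop:stab}(iii), Corollary~\ref{cor:close} and \eqref{e:var} respectively, each replacement costs at most $C\beta\|f\|_\infty$ in $\|\cdot\|_\tau$. Next move the convolution with $\varrho$ from $h$ to $g$. This costs $C\tau^{-1/2}\|f\|_\infty$, because $\|\nabla P_{r-s}\|_{L^1}\le C\tau^{-1/2}$. What remains is $P_{r-\tau/8}f+O(\delta\|f\|_\infty)$. Since $\tau\ge\beta^{-1/10}$, the second bound in Proposition~\ref{prop:stab}(iii) gives the claim.
\end{proof}

\begin{lemma}\label{lem:smooth}
There are times $s_*\le\tau_*\le\ell^Ct$ with the following property. Suppose that $|F|_j\le\beta^{-M}$ and that $|F|\le D$ on $\CA_j$, where $D\ge1$. Then $\CT_{s_*}F$ and $\CS_{s_*}F$ are $\ell^CD/\beta$-Lipschitz for $d_{\tau_*}$ on $\CA_{j+3/4}$, up to a negligible error.
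\end{lemma}

\begin{proof}
Suppose that $F$ is $\lambda$-Lipschitz for $d_\tau$, and let $d=d_{\ell^4\tau}(\phi,\psi)$. We claim that
\[
|\CT_\tau F(\phi)-\CT_\tau F(\psi)|\le(\beta^{1/30}\lambda+C\ell^5D/\beta)\,d
\]
up to a negligible error. This is trivial if $d\ge\beta\ell^{-5}$. Otherwise, let $f$ be the restriction of $P_{\tau/8}(\phi-\psi)$ to the ball of radius $\ell^2\sqrt\tau$. Then
\[
\|f\|_\infty+d_\tau(\phi,\psi)\le C\ell^2d,\qquad d_\tau(f,P_{\tau/8}(\phi-\psi))\le\beta d .
\]
Lemma~\ref{lem:control} bounds $\E|F(u^{\psi,h}_\tau)-F(u^\phi_\tau)|$ by $\beta^{1/30}\lambda d$. Girsanov's theorem gives
\[
|\E F(u^{\psi,h}_\tau)-\E F(u^\psi_\tau)|\le D\,\E|\CE(h)-1|\le CD\ell^4d/\beta,
\]
which proves the claim. Apply it $30M$ times, starting from $\tau=8t$ and multiplying $\tau$ by $\ell^4$ each time. The first application is valid on $\CA_{j+1/2}$, and each later one reduces the radius of this set by $2\Lambda$.
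\end{proof}

\subsection{Expansion of an observable}

Let $X$, $\nabla X$ and $\Delta X$ denote the value and the derivatives of $P_{t'}\phi$ at the origin.

\begin{lemma}\label{lem:expand}
Let $K$ be symmetric with $\|K\|_j\le1$, and let $U=\CS_{t'-t}K$. There are periodic functions $g_0,g_1,g_2$, depending linearly on $K$, with $|g_i^{(l)}|\le L^{O(1)}\beta^{-l}$ for $l\le3$, such that on $\CA_{j+1}$
\begin{equation}\label{e:expand}
U=g_0(X)+g_1(X)\frac{t'|\nabla X|^2}{\beta^2}+g_2(X)\frac{t'\Delta X}\beta+O(\ell^CL^{-3}w_{j+1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $K^\flat$ be $K$ truncated at $\pm L^4$, and let $U^\flat=\CS_{t'-t}K^\flat$. By \eqref{e:weight}, $|U-U^\flat|\le\ell^CL^{-4}$ when $\oo\le L$. Put $\tau=\tau_*$ and $s_0=t'-t-s_*-\tau$. Let $f$ be the restriction of $P_{s_0+\tau/8}\phi-m$ to the ball of radius $\ell^2\sqrt\tau$. By \eqref{e:der}, $\|f\|_\infty\le\ell^C\beta\oo/L$. Assume first that $\oo\le L\ell^{-C}$, with $C$ so large that $\|f\|_\infty\le\beta\ell^{-3}$.

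Let $z=v^\phi-v^m$. Integrating \eqref{e:iso} in time gives $\int_0^{t'}\|z_s\|_{t'}^2ds\le Ct'\beta^2\oo^2$. Proposition~\ref{prop:stab}(iii), applied from time $s$ and averaged over $s\le s_0$, gives $\|z_{s_0}\|_{t'}\le C\beta\oo$. It\^o's isometry gives
\[
\|P_{\tau/8}z_{s_0}-(P_{s_0+\tau/8}\phi-m)\|_{t'}\le C\beta^2L\,\oo .
\]
Now apply Lemma~\ref{lem:control} on $[s_0,s_0+\tau]$, conditionally on $\CF_{s_0}$, with $\psi=v^m_{s_0}$. The shift $h$ brings $v^m$ within distance $L^{O(1)}\beta^{1+1/20}$ of $v^\phi$. By Lemma~\ref{lem:smooth} and Girsanov's theorem,
\[
U^\flat(\phi)=\E\bigl[K^\flat(v^m_{t'-t})\,\CE(h)\bigr]+O(\beta^{1/30}).
\]
For fixed $m$, the expectation depends on $\phi$ only through $f$, and $h$ is linear in $f$.

We have $\|K^\flat(v^m_{t'-t})\|_{L^2}\le\ell^C$ and $\|h\|_{L^2}\le\ell^C\oo/L$. Expand $\CE(h)$ to second order in $h$; the error is $O(\|h\|_{L^2}^3)$ in $L^2$. On the ball, \eqref{e:der} gives
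\[
f(y)=y\cdot\nabla X+\tfrac12y\cdot\nabla^2X\,y-\tfrac12(t'-s_0-\tau/8)\Delta X+O(\ell^C\beta\oo L^{-3}).
\]
Thus, up to the error in \eqref{e:expand}, $U$ is a linear combination of $1$, $\nabla X$, $\nabla^2X$ and $\nabla X\otimes\nabla X$, with coefficients that are periodic in $m$. The construction commutes with the symmetries of the square. So the vector coefficient vanishes and the two matrix coefficients are scalar. This proves \eqref{e:expand} for these $\phi$, with $|g_0|\le\ell^C$ and $|g_1|+|g_2|\le\ell^CL^{-2}$. If $\oo>L\ell^{-C}$, these bounds and \eqref{e:weight} show that every term in \eqref{e:expand} is $O(\ell^C(\oo/L)^3)$, so it holds there too.

It remains to make the $g_i$ smooth and linear in $K$. Choose $p\in2\pi T^{-1/2}\N$ with $p\asymp t'^{-1/2}$. Let $\phi_1$ and $\phi_2$ be the multiples of $\sin px_1$ and of $e^{-p^2t'/2}-\cos px_1$ for which $(X,t'|\nabla X|^2/\beta^2,t'\Delta X/\beta)$ equals $(0,1,0)$ and $(0,0,1)$. They have $\oo\le C$. By \eqref{e:expand} we may replace $g_0(m)$ by $U(m)$, and $g_i(m)$ by $U(m+\phi_i)-U(m)$ for $i=1,2$. Comparing with $U^\flat$ and using Lemma~\ref{lem:smooth}, these functions are within $\ell^CL^{-4}$ of $L^6/\beta$-Lipschitz functions. Finally we mollify them at scale $\beta L^{-10}$.
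\end{proof}

\subsection{Approximate eigenvectors}

Define
\[
\gamma(q)=\Bigl(\frac{2\pi}{\int_0^1J(q,m)^{-1/2}dm}\Bigr)^2,\qquad
\theta(q,m)=\sqrt{\gamma(q)}\int_0^mJ(q,m')^{-1/2}dm',
\]
so that $J\theta'^2=\gamma$ and $\theta(q,m+1)=\theta(q,m)+2\pi$. By backward uniqueness for the linear equation $\partial_q=\frac12J\partial_m^2$, the function $J(q,\cdot)$ is never constant. So \eqref{e:length} gives
\begin{equation}\label{e:mono}
\inf_{q\le2}\frac{d\gamma}{dq}>0 .
\end{equation}
Let $c_*=\log\frac43$. Define real smooth functions $\alpha(q,m)$ and $\varpi(q)$ by
\[
J\theta'\alpha'=\varpi+\partial_q\theta-\tfrac12J\theta''+c_*J'\theta',\qquad\alpha(q,0)=\alpha(q,1)=0 .
\]
For integers $|k|\le L^A/\beta$ set
\[
e_k=e^{\alpha+ik\theta},\qquad\sigma_k=-\tfrac12k^2\gamma+ik\varpi,\qquad\Delta_k=1-\tfrac12\beta^2k^2\gamma .
\]
Collecting the terms of order $\beta^{-2}$ and $\beta^{-1}$, we find
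\begin{equation}\label{e:WKB}
\bigl(-\partial_q+\tfrac12J\partial_m^2+\tfrac12c_*\beta^2JJ'\partial_m^3\bigr)e_k=\bigl(\sigma_k+ic_*k\Delta_kJ'\theta'+O(L^{O(1)})\bigr)e_k .
\end{equation}
The corresponding observables are
\[
\Phi_k(r,\phi)=e_k(q(r),P_r\phi(0))+\hat e_k(q(r),P_r\phi(0))\,Y_r(\phi),
\]
where
\[
\hat e_k=\tfrac12\beta^2J'e_k'',\qquad Y_r(\phi)=\int_0^{r/2}(P_{r-a}\phi-P_r\phi)(0)\,\frac{da}a .
\]
The kernel of $Y_r$ has mean zero and is bounded by $CP_{2r}$.

In the rest of this subsection, $\lesssim$ denotes an inequality up to a factor $L^{O(1)}$.

\begin{lemma}\label{lem:QV}
Let $\phi\in\CA_0$ and $r_0\in[t',2t']$. For $s\le t'-t$ set $r=r_0-s$ and
\[
X_s=P_rv^\phi_s(0),\qquad Y_s=Y_r(v^\phi_s),\qquad Z_s=P_{r/2}v^\phi_s(0)-X_s .
\]
Define $\Sigma^\times$ by $d\langle X,Y\rangle=\beta^2\mm(r)\Sigma^\times ds$, and write $[\xi]_p^p=t'^{-1}\int_0^{t'-t}\E|\xi_s|^pds$. With $J$ and $J'$ evaluated at $(q(r),X_s)$,
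\begin{gather*}
[Y]_2+[Z]_2+[\Sigma-J]_2\lesssim\beta(1+\oo),\qquad[\Sigma^\times-c_*J]_1\lesssim\beta(1+\oo)+t^{-1/2},\\
[\Sigma-J-J'Z]_1\lesssim(\beta^2+\beta t^{-1/2})(1+\oo)^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\tilde v_s=\E[v_s|\CF_{(s-\beta^4t)\vee0}]$. By \eqref{e:zeta}, \eqref{e:der} and the definition of $\oo$, we have $[d_{t'}(\tilde v,X)]_2\lesssim\beta(1+\oo)$. For kernels $|\psi|\le CP_{2r}$, \eqref{e:zeta} and \eqref{e:repl} give
\[
\Bigl[\int\psi\,(v-\tilde v)\Bigr]_2+\Bigl[\int\psi\,\bigl(G^2(v)-J(q(r),\tilde v)\bigr)\Bigr]_2\lesssim\beta^2 .
\]
Where $\kappa(y-y')\ne0$, we have
\[
\E|v_s(y)-v_s(y')|^2\le C\bigl(\beta^2+|P_s\phi(y)-m|^2+|P_s\phi(y')-m|^2\bigr).
\]
So the contribution to $\Sigma$ of the double integral in \eqref{e:Sigma} is bounded, and is $\lesssim\beta^2(1+\oo)^2$ in $[\cdot]_1$. In the other term of \eqref{e:Sigma}, replace $G^2(v)$ by $J(q(r),\tilde v)$, expand around $X_s$ to order zero or one, and use \eqref{e:Q}. This gives all the bounds except the one on $\Sigma^\times$.

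For $\Sigma^\times$, let $\psi$ be the kernel of $Y_r$, and replace $G(v(y))G(v(y'))$ by $G^2(v(y))$. This costs $\lesssim\beta(1+\oo)$. The resulting kernel $P_r\cdot(\kappa*\psi)$ is bounded by $CP_r/r$. Up to a relative error $O(r^{-1/2}+\beta^2)$, its integral is
\[
\int_0^{r/2}\Bigl(\frac2{2r-a}-\frac1r\Bigr)\frac{da}a=\frac{c_*}r .
\]
We conclude by expanding to order zero.
\end{proof}

Set $\Phi_{k,j}=\Phi_k(t_j,\cdot)$ and $\lambda_{k,j}=L^2\exp\int_{q(t_j)}^{q(t_{j+1})}\sigma_k\,dq$. Then $|\lambda_{k,j}|=L^{2\Delta_{k,j}}$, where
\[
\Delta_{k,j}=1-\tfrac12\beta^2k^2\gamma_j,\qquad\gamma_j=\frac1{2\log L}\int_{t_j}^{t_{j+1}}\gamma(q(r))\,\mm(r)\,dr .
\]
Since $r\mm(r)$ is increasing, \eqref{e:mono} implies
\begin{equation}\label{e:gap}
\gamma_j\asymp1,\qquad\gamma_{j+1}-\gamma_j\ge\beta^2/C .
\end{equation}

\begin{lemma}\label{lem:mode}
On $\CA_0$ we have
\[
|L^2\CS_{t'-t}\Phi_{k,j}-\lambda_{k,j}\Phi_{k,j+1}|\lesssim\bigl(\beta^2+\beta(1\wedge|\Delta_{k,j}|)+\beta t^{-1/2}\bigr)w_{j+1}.
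\]
\end{lemma}

\begin{proof}
Take $r_0=t'$ in Lemma~\ref{lem:QV}. The drift of $Y_s$ comes from the upper limit of its integral, and equals $-Z_s/r$. By It\^o's formula, the drift of $\Phi_k(r,v_s)$ divided by $\mm(r)$ is
\[
\beta^2\bigl(-\partial_qe_k+\tfrac12\Sigma e_k''\bigr)-\frac{\hat e_kZ}{r\mm(r)}+\beta^2\Sigma^\times\hat e_k'+\beta^2Y\bigl(-\partial_q\hat e_k+\tfrac12\Sigma\hat e_k''\bigr).
\]
Derivatives of $e_k$ and $\hat e_k$ of order $l$ are $\lesssim\beta^{-l}$. In the first term, replace $\Sigma$ by $J+J'Z$. The new term $\hat e_kZ$ cancels the second term, up to the error in \eqref{e:Q}. In the third term, replace $\Sigma^\times$ by $c_*J$. This produces the third derivative in \eqref{e:WKB}, up to an error $\lesssim\beta^2$. The last term equals $\beta^2\sigma_k\hat e_kY$, up to an error $\lesssim|Y|(\beta+|\Sigma-J|)$.

The displayed expression is therefore $\beta^2\sigma_k\Phi_k+\xi$, with
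\[
[\xi]_1\lesssim\Bigl(\beta^2+\beta t^{-1/2}+\beta\sup_{t\le r\le t'}|\Delta_k(q(r))|\Bigr)(1+\oo)^2 .
\]
By \eqref{e:Q}, the supremum is $\lesssim(1\wedge|\Delta_{k,j}|)+\beta^2+t^{-1/2}$. Since $\operatorname{Re}\sigma_k\le0$, Duhamel's formula gives the claim.
\end{proof}

\subsection{The step}\label{sec:step}

One marginal observable, of the type $|\nabla u|^2$, is not a coboundary of periodic observables. We carry it along with the index $\star$. With $a_j=L^{-A}t_j$ and $X_j=P_{t_j}\phi(0)$, set
\[
\Phi_{\star,j}=L^A\beta^{-2}(\CS_{a_j}-P_{a_j})X_j^2,\qquad\lambda_{\star,j}=1 .
\]
This is a multiple of a difference of two variances, so it is symmetric. Sums over $k$ now include $\star$. We have $|\Phi_{k,j}|_j\le\beta^{-O(1)}$ for all $k$. Define $\epsilon_{\star,j}=\beta^3$ and, for $k\ne\star$,
\[
\epsilon_{k,j}=\beta^{0.9}\bigl(\beta+(1\wedge|\Delta_{k,j}|)+t_j^{-1/2}\bigr)+\beta^{0.8}\mathbf 1_{j=1}.
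\]

\begin{proposition}\label{prop:step}
Let $K$ be symmetric with $\|K\|_j\le1$. Modulo coboundaries of level $j+1$ and cost $\beta^{-O(1)}$,
\begin{align*}
L^2\CT_{t'-t}\Phi_{k,j}&=\lambda_{k,j}\Phi_{k,j+1}+E_{k,j},&&\|E_{k,j}\|_{j+1}\le\epsilon_{k,j},\\
L^2\CT_{t'-t}K&=\textstyle\sum_kb_k\Phi_{k,j+1}+K',&&\|K'\|_{j+1}\le\tfrac12,\quad\textstyle\sum_k|b_k|\le\beta^{-0.6}.
\end{align*}
The observables $E_{k,j}$ and $K'$ are symmetric. All terms are given by formulae that are linear in $K$ and make sense without $(\mathrm H_j)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:smooth} with $D=\beta^{-O(1)}$ and Proposition~\ref{prop:stab}(iii), $|\CT_{t'-t}K|_{j+1}\le\beta^{-O(1)}$. All the other terms below satisfy the same bound directly. So the second half of the norm $\|\cdot\|_{j+1}$ is at most $\beta^{M-O(1)}\le\beta^4$ for each remainder. By Corollary~\ref{cor:close}, exchanging $\CS$ and $\CT$ in any term changes it by at most $\beta^4$ on $\CA_{j+1}$. It therefore suffices to prove weighted supremum bounds for $\CS$, with coboundaries in which $\CS$ acts on symmetric observables only.

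For $k\ne\star$, the first line is Lemma~\ref{lem:mode}. For $k=\star$, note that $\CS_{t'-t}X_j^2=X_{j+1}^2+V$, where the variance $V$ is symmetric. So $\CS_{t'-t}\Phi_{\star,j}$ differs by a coboundary from the symmetric observable $\Psi=L^A\beta^{-2}(\CS_{a_j}-P_{a_j})X_{j+1}^2$. Also
\[
\Phi_{\star,j+1}=\sum_{l+l'=L^2-1}\CS_{la_j}P_{l'a_j}\Psi,
\]
which differs from $L^2\Psi$ by a coboundary.

For the second line we start from \eqref{e:expand}. Write $a=a_{j+1}$ and $X=X_{j+1}$. Suppose that $|\Pi^{(l)}|\le L^{O(1)}t'\beta^{-l}$ for $1\le l\le3$, with the exponent coming from Lemma~\ref{lem:expand}. We claim that, if $A$ is large enough,
\begin{align}
\tfrac2a(P_a-1)\Pi(X)&=\Pi'(X)\Delta X+\Pi''(X)|\nabla X|^2+O(L^{-4}w_{j+1}),\label{e:cob1}\\
\tfrac2a(\CS_a-P_a)\Pi(X)&=\Pi''(X)\bigl(\beta^2J(q(t'),X)/t'-|\nabla X|^2\bigr)+O(L^{-4}w_{j+1}).\label{e:cob2}
\end{align}
The first identity is Taylor's formula, whose remainder is at most $L^{O(1)-A/2}w_{j+1}$ by \eqref{e:der}. For the second, expand $\Pi$ around $P_aX$ in both terms. The linear parts vanish, so no bound on $\Pi'$ is needed. The quadratic part of the second term gives $\Pi''|\nabla X|^2$. That of the first involves
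\[
\Var P_{t'}v_a(0)=\beta^2\int_0^a\mm(t'+a-s)\,\E\Sigma_s\,ds,
\]
which is evaluated by Lemma~\ref{lem:QV} and \eqref{e:Q}. The total error is at most $(L^{O(1)-A/2}+L^C\beta^{1/20})w_{j+1}$.

We remove the last term of \eqref{e:expand} by \eqref{e:cob1} with $\Pi'=t'g_2/\beta$; the coboundary used is symmetric. This replaces $g_1$ by $\tilde g=g_1-\beta g_2'$. Next we remove the gradient term by \eqref{e:cob2} with $\Pi''=t'\tilde g/\beta^2$. Here $\Pi$ is the sum of a periodic function, which gives a coboundary, and a multiple of $m^2$, which gives a multiple of $\Phi_{\star,j+1}$. What is left is $g(X)$, where $g=g_0+\tilde gJ$ satisfies $|g|+\beta|g'|\le L^{O(1)}$.

Regard $ge^{-\alpha}$ as a $2\pi$-periodic function of $\theta$, at $q=q(t')$. Its Fej\'er mean of order $L^A/\beta$ approximates it within $L^{-4}$. This defines the $b_k$, and Parseval's identity gives $\sum|b_k|\le L^{O(1)}\beta^{-1/2}$. Finally, \eqref{e:der} gives $|\Phi_{k,j+1}-e_k(q(t'),X)|\le L^{O(1)}\beta\oo$. Hence
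\[
|K'|\le\bigl(\ell^CL^{-1}+L^{O(1)}\beta^{1/2}\bigr)w_{j+1},
\]
which completes the proof.
\end{proof}

\section{Construction of the counterterm}\label{sec:fix}

\subsection{The first scale}

Let $\mathcal B$ be the compact convex set of vectors $(c_{k,1})$ such that $c_{\star,1}=0$, $c_{-k,1}=\overline{c_{k,1}}$, $c_{k,1}=0$ when $\Delta_{k,1}\le0$, and $\sum_k\epsilon_{k,1}|c_{k,1}|\le\mu$. To such a vector we associate the real periodic function
\[
R=\sum_k\rho_k\,e_k(0,\cdot),\qquad\rho_k=\frac{c_{k,1}}{t_1}\exp\Bigl(-\int_0^{q(t_1)}\sigma_k\,dq\Bigr).
\]
If $\Delta_{k,1}>0$, then $|k|\le C/\beta$ and $\frac12\beta^2k^2\gamma(q)\le1+Ct_1^{-1/2}$ for $q\le q(t_1)$. Hence $|\rho_k|\le C|c_{k,1}|$ and $\|R\|_{\mathcal C^1}\le C\beta^{-1}\sum|c_{k,1}|$. By \eqref{e:F0}, $(\mathrm H_0)$ holds. Define $F_1=\CT_{t_1}F_0$ and $K_1=t_1F_1-\sum_kc_{k,1}\Phi_{k,1}$.

\begin{lemma}\label{lem:first}
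We have $\|K_1\|_1\le\beta^{0.8}\sum_k|c_{k,1}|+\beta^3\mu$.
\end{lemma}

\begin{proof}
Let $r=t_1-s$ and $X_s=P_rv^\phi_s(0)$. On this range $J=G^2+O(\beta^2\ell)$, and \eqref{e:zeta} gives $\|v_s(y)-P_s\phi(y)\|_{L^2}\le C\beta\sqrt\ell$. We control the oscillation of $P_s\phi$ by \eqref{e:der} for $s\ge t_1/2$, and by the definition of $\oo_{t_1}$ for $s\le t_1/2$. This gives
\[
\int_0^{t_1}\mm(r)\,\E|\Sigma_s-J(q(r),X_s)|\,ds\le\beta\ell^Cw_1 .
\]
It\^o's formula for $e_k(q(r),X_s)$ and \eqref{e:WKB} then show that, for $|k|\le C/\beta$,
\[
\E\,e_k(0,v^\phi_{t_1}(0))=\exp\Bigl(\int_0^{q(t_1)}\sigma_k\,dq\Bigr)\Phi_{k,1}(\phi)+O(\beta\ell^Cw_1).
\]
Since $t_1\beta\ell^C\ll\beta^{0.8}$, the supremum bound follows from \eqref{e:F0} and Corollary~\ref{cor:close}. The bound on $\beta^M|K_1|_1$ follows from \eqref{e:F0} and Proposition~\ref{prop:stab}(iii).
\end{proof}

\subsection{The fixed point problem}

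For $1\le j<\bar\jmath$, let $b_{k,j}$ and $K_j'$ be given by the formulae of Proposition~\ref{prop:step} applied to $K_j$. Define recursively
\begin{gather}
c_{k,j+1}=\lambda_{k,j}c_{k,j}+b_{k,j},\qquad K_{j+1}=K_j'+\sum_kc_{k,j}E_{k,j},\label{e:rec}\\
t_{j+1}F_{j+1}=\sum_kc_{k,j+1}\Phi_{k,j+1}+K_{j+1}.\notag
\end{gather}
For fixed $\eps$ and $\delta$, the $K_j$ are jointly continuous in $(R,\phi)$ and grow at most quadratically in $\phi$. By dominated convergence, the $b_{k,j}$ and $c_{k,j}$ are continuous functions on $\mathcal B$. Set
\[
\Theta_j=\sum_{i\le j}\sum_k\epsilon_{k,i}|c_{k,i}| .
\]

\begin{lemma}\label{lem:boot}
If $\Theta_j\le2\mu$, then $(\mathrm H_j)$ holds and $\sum_{i\le j,\,i<\bar\jmath}\sum_k|b_{k,i}|\le C\beta^{-0.6}\mu$.
\end{lemma}

\begin{proof}
Suppose that $(\mathrm H_i)$ holds for some $1\le i<\bar\jmath$. Apply Proposition~\ref{prop:step} to $K_i/(\|K_i\|_i+\beta^3\mu)$. This gives $\sum_k|b_{k,i}|\le\beta^{-0.6}(\|K_i\|_i+\beta^3\mu)$ and
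\[
\|K_{i+1}\|_{i+1}\le\tfrac12\|K_i\|_i+\sum_k\epsilon_{k,i}|c_{k,i}|+\beta^3\mu .
\]
Together with Lemma~\ref{lem:first}, this shows that $(\mathrm H_{i-1})$ implies $\sum_{l\le i}\|K_l\|_l\le C\mu$ for $i\le j$. Since $\epsilon_{k,l}\ge\beta^3$, it also implies $t_l|F_l|_l\le\beta^{-M-O(1)}\mu$ for $l\le i$. Now $F_{i-1}-F_i$ is the sum of a term $(1-\CT_a)F_{i-1}$ and of the coboundaries of Proposition~\ref{prop:step} divided by $t_i$. Its cost is therefore at most $\beta^{-M-O(1)}\mu/t_i$. As $\mu=\beta^{2M}\varsigma$, $(\mathrm H_i)$ follows, and we conclude by induction.
\end{proof}

Let $j_k$ be the first $j\ge1$ with $\Delta_{k,j}\le0$, or $\bar\jmath$ if there is none up to that level. Let $j_\star=1$. The next lemma is where \eqref{e:length} is used.

\begin{lemma}\label{lem:Green}
Let $\tilde c_{j+1}=\lambda_{k,j}\tilde c_j+\tilde b_j$ for $1\le j<\bar\jmath$, with $\tilde c_{j_k}=0$. Then
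\[
\sum_j\epsilon_{k,j}|\tilde c_j|\le C\beta^{0.8}\sum_i|\tilde b_i| .
\]
\end{lemma}

\begin{proof}
For $k=\star$ this follows from $\bar\jmath\le\beta^{-2}$. For the other $k$, by linearity we may assume that $\tilde b_i=1$ for one $i$ and that the other $\tilde b_j$ vanish. By \eqref{e:gap}, $\Delta_{k,j}$ is positive for $j<j_k$, nonpositive for $j_k\le j<\bar\jmath$, and satisfies $|\Delta_{k,j}|\ge\beta^2(|j-j_k|-1)/C$.

If $i\ge j_k$, then $\tilde c_j$ vanishes for $j\le i$, and equals $\prod_{i<l<j}\lambda_{k,l}$ for $j>i$. If $i<j_k$, it vanishes for $j>i$, and equals $-\prod_{j\le l\le i}\lambda_{k,l}^{-1}$ for $j\le i$. In both cases every factor has modulus $L^{-2|\Delta_{k,l}|}\le1$. Hence $|\tilde c_j|\le C\exp(-\beta^2(j-i)^2/C)$, and $\sum_j|\tilde c_j|\le C/\beta$. Telescoping the products gives $\sum_j(1\wedge|\Delta_{k,j}|)|\tilde c_j|\le C$. Since $\sum_jt_j^{-1/2}\le C$, the claim follows.
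\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\chi\colon\R_+\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Given a point of $\mathcal B$, set $\tilde b_{k,j}=\chi(\Theta_j/\mu)\,b_{k,j}$, and let $\tilde c_{k,j}$ be the corresponding solution in Lemma~\ref{lem:Green}. Since $\Theta_j$ is nondecreasing, Lemmas~\ref{lem:boot} and~\ref{lem:Green} give
\begin{equation}\label{e:gain}
\sum_{j,k}\epsilon_{k,j}|\tilde c_{k,j}|\le C\beta^{0.8}\beta^{-0.6}\mu\le\mu .
\end{equation}
Thus $(c_{k,1})\mapsto(\tilde c_{k,1})$ maps $\mathcal B$ continuously into itself. By Brouwer's theorem it has a fixed point, and we take the corresponding $R$.

Suppose that $c$ and $\tilde c$ agree up to level $j$. Then $\Theta_j\le\mu$ by \eqref{e:gain}, so $\tilde b_{k,j}=b_{k,j}$, and by \eqref{e:rec} they also agree at level $j+1$. Consequently $\Theta_{\bar\jmath}\le\mu$, and $(\mathrm H_{\bar\jmath})$ holds. The rescaled initial condition belongs to $\CA_{\bar\jmath+1/2}$. Corollary~\ref{cor:close} with $\tau=T$ completes the proof.
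\end{proof}

\appendix
\section{Estimates for one time step}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Write $D=-\frac12\beta^2\kappa(0)GG'$. On $[0,\delta]$ we have $\eta=B_\delta/\delta$ and $\|\eta\|_{\mathcal C^1}\le\delta^{-1/2}\Upsilon$. Duhamel's formula gives $|u_s-P_s\phi|\le C\sqrt\delta\,\Upsilon$. The difference of two solutions solves a heat equation with a potential bounded by $C\delta^{-1/2}\Upsilon$. Its source is the forcing, or the difference of the noises multiplied by $\beta G$. The last two statements of the lemma follow from Gronwall's lemma and the Gaussian tails of $P_s$.

Now let $\phi\in\CA_0$. For $s\le\delta$,
\begin{equation}\label{e:freeze}
|P_s\phi(y)-\phi(x)|\le\beta^{-O(1)}\delta^{1/4}(1+|x-y|/\sqrt\delta).
\end{equation}
Iterate Duhamel's formula once, and use \eqref{e:freeze} to freeze at $x$ the coefficients of the terms of order $\delta$. This gives
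\begin{align*}
S\phi(x)={}&P_\delta\phi(x)+\beta\int_0^\delta P_{\delta-s}\bigl(G(P_s\phi)\eta\bigr)(x)\,ds+\delta R(\phi(x))\\
&+\tfrac12\beta^2GG'(\phi(x))\bigl(B_\delta(x)^2-\kappa(0)\delta\bigr)+O(\beta^{-O(1)}\delta^{5/4}\Upsilon^3).
\end{align*}
The integral is centred, and differs from $\beta P_\delta(G(\phi)B_\delta)$ by $O(\beta^{-O(1)}\delta^{3/4}\Upsilon)$. The term containing $GG'$ is centred as well. This proves \eqref{e:N}.

As $\CA_0$ is convex, for \eqref{e:NLip} it is enough to bound derivatives. Let $b$ be a planar Brownian motion started at $x$, with expectation $\mathsf E$. By the Feynman--Kac formula, the derivative of $S\phi(x)$ in the direction $f$ is $\mathsf E[f(b_\delta)e^I]$, where
\[
I=\int_0^\delta\bigl(\beta G'(u)\eta+D'(u)+R'(u)\bigr)(s,b_{\delta-s})\,ds .
\]
Let $I_1=\beta\int_0^\delta(G'(P_s\phi)\eta)(b_{\delta-s})\,ds$ and $\Upsilon'=\Upsilon+\delta^{-1/2}\sup_{s\le\delta}|b_s-x|$. The same expansion gives
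\[
e^I=1+I_1+\tfrac12\beta^2(GG')'(\phi(x))\bigl(B_\delta(x)^2-\kappa(0)\delta\bigr)
+O\bigl(\beta^{-O(1)}\delta(\delta^{1/4}+\|R'\|_\infty)\Upsilon'^{\,C}e^{C\sqrt\delta\Upsilon}\bigr).
\]
For each path $b$, the second and third terms are centred in the noise. Moreover
\[
I_1=\beta\bigl(G'(\phi)B_\delta\bigr)(b_\delta)+O(\beta^{-O(1)}\delta^{3/4}\Upsilon'^{\,2}),
\]
and the first term here produces the derivative of $\beta P_\delta(G(\phi)B_\delta)$. The Cauchy--Schwarz inequality for $\mathsf E$ now gives \eqref{e:NLip}.
\end{proof}

\begin{thebibliography}{DGr24}\small
\bibitem[CSZ17]{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras. Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} \textbf{27} (2017).
\bibitem[CS17]{CS} A.~Chandra and H.~Shen. Moment bounds for SPDEs with non-Gaussian fields and application to the Wong--Zakai problem. \emph{Electron. J. Probab.} \textbf{22} (2017).
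\bibitem[DS26]{DS} Y.~Deng and H.~Shen. The four-dimensional Anderson model: a case study for critical SPDEs. arXiv:2607.10105.
\bibitem[DGr23]{DGr1} A.~Dunlap and C.~Graham. Renormalization flow for the 2D nonlinear stochastic heat equation: pointwise statistics and universality. arXiv:2308.11850.
\bibitem[DGr24]{DGr2} A.~Dunlap and C.~Graham. Edwards--Wilkinson fluctuations in subcritical 2D stochastic heat equations. arXiv:2405.09520.
\bibitem[DG22]{DG} A.~Dunlap and Y.~Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} \textbf{50} (2022).
\bibitem[Fer26]{Fer} L.~Ferdinand. Local well-posedness of the multicomponent dynamical $\Phi^4_4$. arXiv:2612.22239.
\bibitem[Fre75]{Fre} D.~A.~Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} \textbf{3} (1975).
\bibitem[GR26]{GR} S.~Gabriel and T.~Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.
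\bibitem[GRZ18]{GRZ} Y.~Gu, L.~Ryzhik and O.~Zeitouni. The Edwards--Wilkinson limit of the random heat equation in dimensions three and higher. \emph{Comm. Math. Phys.} \textbf{363} (2018).
\bibitem[Hai14]{Hai} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} \textbf{198} (2014).
\bibitem[HM06]{HM} M.~Hairer and J.~C.~Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} \textbf{164} (2006).
\bibitem[HP15]{HP15} M.~Hairer and \'E.~Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} \textbf{67} (2015).
\bibitem[HP21]{HP21} M.~Hairer and \'E.~Pardoux. Fluctuations around a homogenised semilinear random PDE. \emph{Arch. Ration. Mech. Anal.} \textbf{239} (2021).
\bibitem[Kot24]{Kot} S.~Kotitsas. The heat equation with time-correlated random potential in $d=2$: Edwards--Wilkinson fluctuations. arXiv:2405.01519.
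\bibitem[Kup16]{Kup} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} \textbf{17} (2016).
\bibitem[NT70]{NT} L.~Nirenberg and F.~Treves. On local solvability of linear partial differential equations. I. Necessary conditions. \emph{Comm. Pure Appl. Math.} \textbf{23} (1970).
\bibitem[Tao22]{Tao} R.~Tao. Gaussian fluctuations of a nonlinear stochastic heat equation in dimension two. arXiv:2204.13866.
\bibitem[Var93]{Var} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic problems in probability theory: stochastic models and diffusions on fractals}, Pitman Res. Notes Math. Ser. \textbf{283} (1993).
\bibitem[WZ65]{WZ} E.~Wong and M.~Zakai. On the convergence of ordinary integrals to stochastic integrals. \emph{Ann. Math. Statist.} \textbf{36} (1965).
\end{thebibliography}
\end{document}
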